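\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Oo}{\mathcal O}
\newcommand{\position}{\operatorname{position}}
\newcommand{\locate}{\operatorname{locate}}
\newcommand{\draw}{\operatorname{draw}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Dynamic Straight-Line Drawings of Dynamic Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a data structure that maintains a crossing-free straight-line drawing of a fully dynamic planar graph on an integer grid of polynomial size. Any edge may be deleted, and any edge may be inserted as long as the graph stays planar. The query $\position(v)$ returns the coordinates of a vertex, and $\locate(p)$ returns the vertex, edge or face that contains a point. The structure is deterministic. It takes $2^{\Oo(\sqrt{\log n})}$ amortized time per update and $2^{\Oo(\sqrt{\log n})}$ worst-case time per query. Sublinear bounds were previously known for combinatorial embeddings, for drawings with bends, and for restricted graph classes or updates, but for straight-line drawings of general planar graphs we know of nothing faster than redrawing in linear time.

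The construction rests on two facts. An edge contraction can be undone in any drawing while losing only a constant factor in resolution. Moreover, a triangulation can be shrunk by a large factor using contractions that each depend on only constantly many regions of a suitable partition.
\end{abstract}

\section{Introduction}

Every planar graph can be drawn with straight edges and without crossings, even if its vertices must lie on a small integer grid. This paper shows how to keep such a drawing available while the graph changes.

Our graph is simple and has a fixed set of $n$ vertices. It starts without edges, and it is updated by edge deletions and by edge insertions that preserve planarity. It need not be connected, and an insertion need not fit the current embedding. A \emph{drawing} places the vertices at distinct integer points so that the segments representing the edges contain no other vertices and meet only in common endpoints. We maintain a drawing with $\Oo(\log n)$-bit coordinates in $n^{o(1)}$ time per operation.

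\subsection{Implicit drawings}

Holm and Rotenberg~\cite{HR17} name graph drawing and chip design as the applications of their dynamic embeddings. Such applications need coordinates in the end, and an embedding supplies only the cyclic order of the edges at each vertex. Computing all coordinates from the embedding takes linear time. Keeping them in a table is no better.

\begin{observation}
There are two planar graphs on $\Oo(n)$ vertices that differ by one deletion and one insertion, such that any two drawings of them disagree on $\Omega(n)$ vertices.
\end{observation}
\begin{proof}
Take a maximal planar graph on $n$ vertices with $\Omega(n)$ vertex-disjoint faces, and an edge $ab$ with incident faces $abx$ and $aby$. Glue two copies along $ab$, and add either $x_1x_2$ or $x_1y_2$. Both results are planar and $3$-connected, so their embeddings are unique up to reflection. The two embeddings differ by mirroring exactly one copy. In that copy all but $\Oo(1)$ faces change orientation, and a triangle cannot change orientation unless one of its vertices moves.
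\end{proof}

We therefore use the model of Cohen, Di Battista, Tamassia and Tollis~\cite{CDTT95}, in which the drawing is stored implicitly and inspected through queries. Our queries do not modify the data structure, so all queries between two updates refer to one and the same drawing.

\subsection{Previous work}

The existence of straight-line drawings is F\'ary's theorem~\cite{Fary48}. De Fraysseix, Pach and Pollack~\cite{FPP90} and Schnyder~\cite{Sch90} showed that an $\Oo(n)\times\Oo(n)$ grid suffices, and such drawings can be computed in linear time.

The combinatorial side of the dynamic problem is well understood. Italiano, La Poutr\'e and Rauch~\cite{ILR93} maintain a fixed embedding in $\Oo(\log^2 n)$ time per operation, and Holm and Rotenberg~\cite{HR17} obtain the same bound while allowing flips of the embedding. Eppstein, Galil, Italiano and Spencer~\cite{EGIS96} test planarity of a dynamic graph in $\Oo(\sqrt n)$ amortized time. Holm and Rotenberg~\cite{HR20} reduced this to $\Oo(\log^3 n)$, and also maintain an embedding.

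Much less is known about geometry. Cohen et al.~\cite{CDTT95} maintain drawings of trees, series-parallel digraphs and planar $st$-digraphs; for the last class they use bends or visibility representations. Goodrich and Pszona~\cite{GP13} treat streamed straight-line drawings of trees and outerplanar graphs. The closest work is that of Bhore, Bose, Cano, Cardinal and Iacono~\cite{BBCCI21}. They maintain the Schnyder drawing of a triangulation in $\Oo(\log n)$ time under \emph{colored flips}, which are the diagonal flips that are compatible with the current Schnyder wood. Their method for preparing an arbitrary diagonal flip may use linearly many colored flips. To the best of our knowledge, no $o(n)$ bound on both update and query time was known for straight-line drawings of general planar graphs.

Several of our tools have older origins. Contracting an edge and restoring it in a drawing goes back to Cairns~\cite{Cairns44}. Removing independent sets of low-degree vertices in logarithmically many rounds is due to Kirkpatrick~\cite{Kir83}, and F\"urer, He, Kao and Raghavachari~\cite{FHKR92} used rounds of contractions to compute grid drawings in parallel. Our regions are tree partitions in the style of Frederickson~\cite{Fre85}, and we bound their degrees by an argument reminiscent of fractional cascading~\cite{CG86}. Stacking $\sqrt{\log n}$ levels, each of which multiplies the number of updates by a small factor, is a common scheme; see for instance~\cite{GRST21}.

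\subsection{Results}

We represent a drawing on an $n^{\Oo(1)}\times n^{\Oo(1)}$ grid and support the following operations.
\begin{description}
\item[insert($u,v$)] Adds the edge $uv$, or reports that this would make the graph non-planar.
\item[delete($u,v$)] Removes the edge $uv$.
\item[position($v$)] Returns the coordinates of $v$.
\item[locate($p$)] Returns the vertex, edge or face of the drawing that contains the point $p$, given with $\Oo(\log n)$ bits.
\end{description}
Each operation takes $2^{\Oo(\sqrt{\log n})}$ time on a word RAM with $\Theta(\log n)$-bit words. The bound is amortized for updates and worst-case for queries (Theorem~\ref{thm:main}).

Two gaps remain. The time is subpolynomial, not polylogarithmic as it is for embeddings. The exponent of the grid size is a large absolute constant, far from the linear side length of static drawings.

\subsection{Paper outline}

Most of the paper concerns triangulations. Section~\ref{sec:geometry} shows that a round of simultaneous contractions can be undone in a drawing at a constant loss of resolution. Section~\ref{sec:coarsen} uses $\Oo(\log r)$ rounds to shrink a triangulation by a factor $\Omega(r)$, in such a way that each coordinate depends on only $\Oo(1)$ coordinates of the smaller triangulation. Section~\ref{sec:maintain} makes this step dynamic and iterates it. There are $\Oo(\log n)$ rounds in total, which gives the polynomial grid, and $\Oo(\log n/\log r)$ levels, which gives the running time. Section~\ref{sec:graphs} passes from triangulations to all planar graphs.

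\section{Contracting and expanding a drawing}\label{sec:geometry}

A \emph{triangulation} is a simple graph on at least four vertices, embedded in the sphere so that every face is bounded by a $3$-cycle, with one face designated as \emph{outer}. We call the faces \emph{triangles} and represent a triangulation by the set of its triangles, each an unordered triple of vertex names. A vertex is \emph{inner} if it is not on the outer triangle. A $3$-cycle that is not a triangle is \emph{separating}; both of its sides contain vertices.

\begin{definition}
The \emph{width} of a triangle in the plane is its least altitude, that is, twice its area divided by its longest side. A \emph{$\delta$-drawing} of a triangulation is a drawing in which the outer triangle bounds the unbounded face and every other triangle has width at least $\delta$.
\end{definition}

We use the standard fact that a placement of the vertices is a drawing if the outer triangle is non-degenerate and all other triangles are non-degenerate and consistently oriented (see, e.g.,~\cite{Lip14}).

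\subsection{Wedges}

A \emph{wedge} with \emph{centre} $w$ and \emph{rim} $p_0,\dots,p_k$ consists of $k\ge1$ consecutive triangles $wp_0p_1,\dots,wp_{k-1}p_k$ around an inner vertex $w$, not including all triangles at $w$. In a drawing, its \emph{angle} is the sum of the angles of these triangles at $w$.

An edge is \emph{contractible} if it lies on no separating $3$-cycle. Let $vw$ be a contractible edge between inner vertices, and let $w,p_0,\dots,p_k$ be the neighbours of $v$ in cyclic order. To \emph{contract $v$ into $w$}, delete the two triangles at $vw$ and replace $v$ by $w$ in the other triangles at $v$. The result is a triangulation with the same outer triangle. The renamed triangles form a wedge with centre $w$ and rim $p_0,\dots,p_k$, which we call \emph{the wedge of $v$}.

The next lemma finds room for $v$ in its wedge. The loss depends neither on $k$ nor on the shape of the drawing. The point is that a narrow wedge is necessarily long, so $v$ can be placed far from $w$.

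\begin{lemma}\label{lem:wedge}
Let $\delta\ge100$. Consider a wedge of angle $\varphi\le3\pi/2$ in a $\delta$-drawing, with centre $w$ and counterclockwise rim $p_0,\dots,p_k$. There is an integer point $z$ such that the triangles
\[
wp_0z,\qquad wzp_k,\qquad zp_{i-1}p_i\quad(1\le i\le k)
\]
are counterclockwise and have width at least $\delta/10$. If $\varphi<\pi/2$, the angles at $z$ of the triangles $zp_{i-1}p_i$ sum to less than $\pi$. The point $z$ can be computed in time polynomial in the bit length of the coordinates.
\end{lemma}
\begin{proof}
Put $w$ at the origin. Let $\sigma=\sin(\varphi/2)$ if $\varphi\le\pi$, and $\sigma=1$ otherwise. Let $t=\delta/(4\sigma)$, and let $z'$ be the point at distance $t$ from $w$ on the bisector of the wedge.

Each $p_i$ lies in a triangle of the wedge whose angle $\theta$ at $w$ satisfies $\sin\theta\le2\sin(\theta/2)\le2\sigma$. The altitude from $p_i$ in that triangle is $|p_i|\sin\theta\ge\delta$. Hence
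\begin{equation}\label{eq:long}
|p_i|\ge 2t .
\end{equation}
The angle between $z'$ and $p_i$ is at most $\varphi/2$, so the cross product satisfies $|z'\times p_i|\le t\sigma|p_i|=\delta|p_i|/4$.

Let $p=p_{i-1}$ and $q=p_i$, and let $\ell$ be the longest side of $wpq$. Then $p\times q\ge\delta\ell$. Twice the signed area of $z'pq$ is
\[
p\times q+z'\times p-z'\times q\;\ge\;\delta\ell-\delta(|p|+|q|)/4\;\ge\;\delta\ell/2 .
\]
By~\eqref{eq:long}, its longest side is at most $\ell+t\le3\ell/2$. So $z'pq$ is counterclockwise and has width at least $\delta/3$.

Twice the signed area of $wp_0z'$ is $|p_0|\,t\sin(\varphi/2)$. As $\varphi\le3\pi/2$, this is at least $|p_0|\,t\sigma/\sqrt2=|p_0|\delta/(4\sqrt2)$. Its longest side is at most $3|p_0|/2$, so its width is at least $\delta/(6\sqrt2)$. The triangle $wz'p_k$ is symmetric.

Let $z$ be an integer point within distance $1$ of $z'$, found by evaluating $z'$ to sufficient precision and rounding. Moving one vertex by at most $1$ changes the width of a triangle by at most $1$. Since $\delta/(6\sqrt2)-1\ge\delta/10$, all widths stay at least $\delta/10$ during the move, and so no orientation changes.

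Finally, $|p_i|\ge\delta\ge100$ and~\eqref{eq:long} give $|z|\le0.51|p_i|$. So the angle at $p_0$ in $wp_0z$ and the angle at $p_k$ in $wzp_k$ are both below $\pi/4$. The angle sum in the statement equals $\varphi$ plus these two angles.
\end{proof}

\subsection{Rounds}

Let $F$ be a set of inner vertices, which we call \emph{free}. A free vertex is \emph{active} if it has a free neighbour. It is \emph{stuck} if it is active but has no contractible edge to a free neighbour.

\begin{definition}
A \emph{round} on $F$ proceeds as follows. Call an active vertex \emph{light} if it has at most $12$ free neighbours at the start of the round, and let all vertices be unmarked. While some unmarked light vertex $v$ has a contractible edge to a free vertex $w$, mark all neighbours of $v$ and contract $v$ into $w$. All choices are made by the order of the vertex names.
\end{definition}

Two free vertices span a contractible edge exactly when they are adjacent and have just two common neighbours. So a round reads and changes only triangles that contain a free vertex.

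\begin{lemma}\label{lem:progress}
A round does not increase the number of active vertices. If it starts with $m\ge4s$ active vertices and ends with at most $s$ stuck ones, then it ends with at most $\frac{51}{52}m$ active vertices.
\end{lemma}
\begin{proof}
A contraction removes an active vertex and makes no vertex active. By planarity, at least $m/2$ vertices are light. An unmarked vertex still has its original neighbours, so at the end every light vertex is contracted, marked or stuck. Each contraction removes or marks at most $13$ light vertices. Hence there are at least $(m/2-s)/13\ge m/52$ contractions.
\end{proof}

\begin{lemma}\label{lem:undo}
Let a round on $F$ turn $T$ into $T'$, and let $\delta\ge10^{14}$. A $\delta$-drawing of $T'$ can be turned into a $(\delta/10^{12})$-drawing of $T$. The procedure moves only free vertices and reads only triangles that contain a free vertex. Its time is polynomial in the number of these triangles and the bit length of the coordinates.
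\end{lemma}
\begin{proof}
When $v$ is contracted, all vertices of its wedge are marked, so no later contraction of the round touches that wedge. Thus $T'$ contains the wedges of all contracted vertices, and no two of them share a triangle. The contractions can therefore be undone in any order.

By planarity we can greedily colour the centres of these wedges with six colours, so that centres adjacent in $T'$ get different colours. Undoing a contraction creates edges only at the restored vertex, which is not a centre. So centres of equal colour never share a triangle. For each colour in turn, we perform two steps on all centres $w$ of that colour.

\begin{enumerate}
\item At most one wedge at $w$ has angle greater than $3\pi/2$. If there is one, say the wedge of $v$, then the other triangles at $w$ form a wedge of angle less than $\pi/2$. Apply Lemma~\ref{lem:wedge} to that complementary wedge. Put $v$ at the old position of $w$, and move $w$ to the point $z$.
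\item Every remaining wedge at $w$ now has angle at most $3\pi/2$; if $w$ was moved, this follows from the angle bound in Lemma~\ref{lem:wedge}. Apply the lemma to each of them, and put its contracted vertex at the point $z$.
\end{enumerate}

Within a step, the lemma is applied to wedges that share no triangle, and no vertex on their rims moves. So each step preserves orientations and divides the guaranteed width by $10$. There are twelve steps.
\end{proof}

\section{Coarsening a triangulation}\label{sec:coarsen}

Running $\Oo(\log n)$ rounds on the whole triangulation would already give a drawing on a polynomial grid. However, the set of vertices on which a coordinate depends could grow by a constant factor in every round. In this section we confine the rounds to zones, so that this set grows by only a constant factor over $\Theta(\log r)$ rounds.

\subsection{Regions, junctions and seams}

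Fix $D=48$ and an integer $r\ge3$. A \emph{region} is a set of triangles that is connected in the dual graph. Given a partition of the triangles into regions, the \emph{region graph} joins two regions if they share an edge. It is a simple minor of the dual graph, and hence planar.

\begin{definition}\label{def:division}
A \emph{division} of $T$ is a partition into regions of at most $r$ triangles each, such that the outer triangle is a region by itself and the region graph has maximum degree at most $D$. It comes with a proper edge colouring of the region graph by the colours $1,\dots,2D-1$.
\end{definition}

The \emph{label set} $\Lambda(v)$ of a vertex is the set of regions that have a triangle at $v$. A vertex is a \emph{junction} if it is on the outer triangle or has at least three labels. Any other vertex with two labels $R,R'$ is a \emph{border vertex} of the pair $\{R,R'\}$.

Around a border vertex $y$, the triangles of each of its two regions are consecutive. Otherwise we could draw two closed curves through $y$, one in each region, that cross exactly once. So exactly two edges at $y$ have $R$ on one side and $R'$ on the other. We call these the \emph{seam edges} of $y$. A \emph{seam} of $\{R,R'\}$ is a maximal set of its border vertices that is connected by seam edges.

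\begin{lemma}\label{lem:junctions}
Let $J=4D^2+3$. Each region is a label of at most $J$ junctions, and each pair of regions has at most $J+1$ seams.
\end{lemma}
\begin{proof}
Walk around an inner junction, starting in a triangle of $R$. Let $R_1$ and $R_2$ be the first two other regions that we meet. Then $R_1$ is adjacent to $R$, and $R_2$ is adjacent to $R$ or $R_1$, so there are at most $2D^2$ choices of $(R_1,R_2)$. Three regions have at most two common vertices, since $K_{3,3}$ is not planar. Together with the three outer vertices, this gives the first bound.

Let $B$ be the graph of all edges with $R$ on one side and $R'$ on the other. Each of $R,R'$ lies in a single face of $B$, and every face of $B$ contains one of them. So $B$ has at most two faces, and hence at most one cycle. Every seam is either such a cycle or the interior of a path of $B$ with both ends at junctions. There are at most $J$ junctions in $B$, so there are at most $J+1$ seams.
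\end{proof}

\subsection{The reduced triangulation}

We contract $T$ in $2D$ \emph{stages}. For $c<2D$, the \emph{zones} of stage $c$ are the pairs of adjacent regions whose edge in the region graph has colour $c$. The zones of stage $2D$ are the single regions. In each zone $Z$ we perform
\[
\rho=\lceil52\ln(6r)\rceil+1
\]
rounds, where the free vertices are the non-junctions $v$ with $\Lambda(v)\subseteq Z$.

A triangle that survives a contraction keeps its region. When $v$ is contracted into $w$, we replace $\Lambda(w)$ by $\Lambda(v)\cup\Lambda(w)$. Thus $\Lambda(w)$ always contains the regions of all triangles at $w$, and a non-junction never has more than two labels. We keep the term border vertex for a non-junction with two labels. The junctions, the seams and the region graph always refer to the original $T$.

All triangles at a free vertex belong to its zone, and the zones of one stage are disjoint. So these zones are processed independently of each other. We call the outcome $\widehat T$ of the last stage the \emph{reduced triangulation}.

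\begin{observation}\label{obs:seams}
The border vertices of a pair are free only in the zone of that pair, and new ones arise only there. Before that zone is processed, no triangle incident to one of its seam edges is deleted.
\end{observation}
\begin{proof}
The first claim is immediate from the definitions. Both ends of a seam edge are junctions or border vertices of the pair. So every edge of a triangle incident to it has an end that has not been free, and no such edge has been contracted.
\end{proof}

\subsection{Stuck vertices}

To bound the size of $\widehat T$, we show that few vertices can be stuck.

\begin{lemma}\label{lem:ear}
If $v$ lies on a separating $3$-cycle, then each side of that cycle contains in its interior a neighbour $p$ of $v$ such that $vp$ is contractible.
\end{lemma}
\begin{proof}
Among the sides of separating $3$-cycles through $v$ that are contained in the given side, choose a minimal one, $S$. Let $vu$ be an edge of its bounding cycle. Since $S$ is not a face, the triangle of $S$ at $vu$ has its third vertex $p$ in the interior of $S$. A separating $3$-cycle through $vp$ would have a side strictly contained in $S$.
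\end{proof}

Consider a zone $Z$ of stage $c$. An \emph{obstacle} for $Z$ is one of the following vertex sets:
\begin{itemize}[noitemsep]
\item a single junction with a label in $Z$;
\item a single border vertex of a pair that meets $Z$ and has colour less than $c$;
\item a seam of a pair that meets $Z$ and has colour greater than $c$.
\end{itemize}
A neighbour of a free vertex has a label in $Z$. So it is either free or lies in an obstacle.

\begin{lemma}\label{lem:stuck}
If $Z$ has at most $K$ obstacles, then at any time during its rounds at most $9K^2$ vertices are stuck.
\end{lemma}
\begin{proof}
Let $v$ be stuck, with a free neighbour $u$. Then $vu$ lies on a separating $3$-cycle $\Delta=vuy$.

We first show that every obstacle $P$ lies in one closed side of $\Delta$. As $P$ is connected and avoids $u$ and $v$, this is clear unless $P$ is a seam containing $y$. In that case one label $R''$ of $y$ is not in $Z$. By Observation~\ref{obs:seams}, the two seam edges of $y$ still delimit a non-empty interval of triangles around $y$, all of which belong to $R''$. The edges $yu$ and $yv$ have free ends, so they are incident only to triangles of $Z$. They therefore neither lie in this interval nor delimit it. Hence both seam edges leave $y$ on the same side of $\Delta$, and $P$ lies in that closed side.

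By Lemma~\ref{lem:ear}, $v$ has contractible edges to vertices $p$ and $q$ in the interiors of opposite sides of $\Delta$. Since $v$ is stuck, $p$ and $q$ are not free, so they lie in obstacles $P$ and $Q$. It suffices to show that at most nine stuck vertices give the same pair $(P,Q)$.

Suppose that $v_1,\dots,v_{10}$ do, and write $\Delta_i,y_i,p_i,q_i$ for the objects belonging to $v_i$. Note that $y_i\notin\{p_i,q_i\}$. The obstacles $P$ and $Q$ lie in opposite closed sides of $\Delta_i$, so every path $p_jv_jq_j$ meets $\Delta_i$. The only vertex of $\Delta_i$ that can be non-free is $y_i$. Thus, for all $i$ and $j$,
\[
v_j\in\Delta_i\qquad\text{or}\qquad y_i\in\{p_j,q_j\}.
\]
At least seven indices $j$ satisfy $y_1\in\{p_j,q_j\}$. Say $2$ is among them; then $y_2\ne y_1$. At least four of these seven also satisfy $y_2\in\{p_j,q_j\}$, and so $\{p_j,q_j\}=\{y_1,y_2\}$. Say $3$ is among these four; then $y_3\notin\{y_1,y_2\}$. So all four vertices $v_j$ lie on the $3$-cycle $\Delta_3$, which is impossible.
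\end{proof}

\begin{lemma}\label{lem:size}
Each region has $\Oo(1)$ triangles in $\widehat T$, where the constant is independent of $r$.
\end{lemma}
\begin{proof}
Define constants by $b_0=0$ and, for $1\le c\le2D$,
\[
K_c=2J+2D(b_{c-1}+J+1),\qquad b_c=36K_c^2+J+1 .
\]
We show by induction that after stage $c<2D$, every pair of colour at most $c$ has at most $b_c$ border vertices.

By Lemma~\ref{lem:junctions} and the induction hypothesis, a zone of stage $c\le 2D$ has at most $K_c$ obstacles. It starts with at most $6r$ free vertices, and $6r\,(51/52)^\rho<1$. So by Lemmas~\ref{lem:progress} and~\ref{lem:stuck}, fewer than $36K_c^2$ vertices are active after its $\rho$ rounds.

Let $c<2D$. A border vertex of the zone that is not active is what remains of an entire component of the graph induced by the free vertices, and that component contained a seam. There are at most $J+1$ such vertices. This completes the induction, since the border vertices of pairs with smaller colours do not change.

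In the zone $\{R\}$ of stage $2D$, all obstacles are single vertices. A free vertex that is not active has at least three neighbours, all of them obstacles. By planarity there are at most $2K_{2D}$ such vertices. So only $\Oo(1)$ vertices of $\widehat T$ have the label $R$, and they span $\Oo(1)$ triangles.
\end{proof}

\subsection{Locality}

Distances between regions are measured in the region graph. Since its degree is at most $D$, only $\Oo(1)$ regions lie within any constant distance of a given one.

\begin{lemma}\label{lem:local}
The triangles of $R$ in $\widehat T$, and all contractions in zones containing $R$, are determined by the part of the division within distance $2D+2$ of $R$. They can be computed from it in $r^{\Oo(1)}$ time.
\end{lemma}
\begin{proof}
Let the \emph{state} of a region consist of its current triangles together with, for each of their vertices, either the fact that it is a junction or its label set. To find the initial state of $R$, walk around each of its vertices until the walk closes or meets a third region. This inspects only regions within distance $2$. In each stage, $R$ belongs to at most one zone. The contractions in that zone, and hence the new state of $R$, depend only on the previous states of the regions in the zone.
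\end{proof}

Let $\lambda=10^{24D\rho}$, and note that $\lambda=r^{\Oo(1)}$. Given a $\delta$-drawing of $\widehat T$ with $\delta\ge100\lambda$, we \emph{lift} it by undoing the $2D\rho$ rounds in reverse order with Lemma~\ref{lem:undo}. Each zone is treated separately. The width parameter passed to Lemma~\ref{lem:undo} starts at $\delta$ and is divided by $10^{12}$ after each round, so it does not depend on the zone.

\begin{lemma}\label{lem:lift}
The lift is a $(\delta/\lambda)$-drawing of $T$, with the outer triangle in the same place. Moreover, the following hold for every region $R$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item The lifted positions of the vertices of $R$ are determined by the positions of $\Oo(1)$ triangles of $\widehat T$, namely those of the regions within distance $2D$ of $R$. They can be computed in time polynomial in $r$ and the bit length of the coordinates.
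\item A point in an inner triangle of $R$ in $\widehat T$ lies, after the lift, in a triangle of a region within distance $2D$ of $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:undo}. Undoing the rounds of a zone reads only triangles of that zone. It moves only vertices all of whose triangles are in that zone. So the drawing of $R$ before a stage is determined by the drawing of its zone after the stage. With Lemmas~\ref{lem:size} and~\ref{lem:local}, this gives (a). All triangles outside the zone stay in place, so the point set covered by the inner triangles of the zone does not change. This gives (b).
\end{proof}

\section{Maintaining a drawing of a triangulation}\label{sec:maintain}

An \emph{update} of a triangulation removes some triangles and adds some triangles, so that the result is again a triangulation. Its \emph{size} is the number of triangles removed or added. To change the outer triangle, the update removes the old one and adds the new one; a triangle may be removed and added in the same update.

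Suppose that the triangulation never has more than $N$ triangles. Set $r=\max\{r_0,2^{\lceil\sqrt{\log N}\rceil}\}$ for a sufficiently large constant $r_0$. Triangles, their incidences and their regions are stored in balanced search trees. Factors polylogarithmic in $N$ are absorbed by $r^{\Oo(1)}$.

\subsection{Updates}

We first maintain a single reduction step.

\begin{lemma}\label{lem:level}
There is an absolute constant $\gamma\ge2$ with the following property. Let $T$ always have at most $M$ triangles, where $r\le M\le N$. We can maintain a division of $T$ and the reduced triangulation $\widehat T$ so that $\widehat T$ always has at most $\gamma M/r$ triangles. Updates of $T$ of total size $U$ cause updates of $\widehat T$ of total size at most $\gamma(U+M)$. The total time, including initialization, is $(U+M)\,r^{\Oo(1)}$.
\end{lemma}
\begin{proof}
A \emph{split} divides a region into two regions. We use splits in three ways.

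\emph{Isolating.} Deleting a triangle from a region leaves at most three components. So at most three splits make the triangle a region by itself.

\emph{Balancing.} While some region $R$ has more than $D=48$ neighbours, do the following. For each neighbour, put one token on a triangle of $R$ adjacent to it; a triangle gets at most three tokens. Take a spanning tree of $R$ in the dual graph and root it at a leaf, so that every node has at most two children. A lowest subtree with at least $12$ tokens has at most $25$. Split $R$ into this subtree and the rest. Both parts have at least $12$ neighbours.

\emph{Rebuilding.} Cut a spanning tree of the dual graph into $\Oo(M/r)$ subtrees of at most $r$ triangles each, which is possible because its degree is at most three. Isolate the outer triangle. Then balance, colour the region graph greedily, and compute $\widehat T$.

We rebuild at the start, and after any update that brings the total size of the updates since the last rebuild to $M/r$ or more. Any other update is handled as follows. Isolate the removed triangles and delete their regions. Make each added triangle a region by itself, and balance. Then colour the new edges of the region graph greedily; $2D-1$ colours suffice. Regions never grow, so the result is a division.

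\medskip\noindent\emph{The number of splits.}
Consider a moment between two rebuilds. Let $k_0=\Oo(M/r)$ be the number of regions just before the balancing of the last rebuild. Let $u$ be the total size of the updates since then, and $s$ the number of balancing splits since then. The current number of regions is $k\le k_0+3u+s$.

If $t$ regions are adjacent to both parts of a split, then the split increases the number of edges in the region graph by $t+1$. Let $A$ be the initial number of edges plus all increases caused by splits and added triangles. Edges disappear only when the region of a removed triangle is deleted, at most three at a time. By planarity, $A\le3k+3u$.

Consider the potential
\[
\Phi=\sum_R\max\{0,\deg(R)-12\}.
\]
Initially it is at most twice the number of edges. An added triangle raises it by at most twice the number of new edges. A split raises the degrees of $t$ other regions by one, and the degrees of its two parts sum to the old degree plus $t+2$. So it raises $\Phi$ by at most $2(t+1)$. For a balancing split the bound is $2(t+1)-12$, because both parts have degree at least $12$. Since $\Phi\ge0$,
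\[
12s\;\le\;2A\;\le\;6k+6u\;\le\;6k_0+24u+6s .
\]
Hence $s\le k_0+4u$. In particular, balancing terminates. As $u<M/r$, only $\Oo(M/r)$ regions are created between two rebuilds, and each split takes $r^{\Oo(1)}$ time. Lemma~\ref{lem:size} now bounds the size of $\widehat T$.

\medskip\noindent\emph{The changes to $\widehat T$.}
By Lemma~\ref{lem:local}, an update can change the triangles of a region in $\widehat T$ only in two cases. Either the region was within distance $2D+2$ of a destroyed region before the update, or it is within that distance of a created region afterwards. At both times the degrees are at most $D$. So we recompute $\Oo(1)$ regions per destroyed or created region, and replace their $\Oo(1)$ triangles in $\widehat T$.

Thus a rebuild, together with all updates up to the next one, changes $\Oo(M/r)$ triangles of $\widehat T$ and takes $M r^{\Oo(1)}$ time. There are at most $1+Ur/M$ rebuilds.
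\end{proof}

\subsection{Position and locate queries}

Let $T_0$ be the given triangulation and $M_0=N$. As long as $M_i\ge r$, apply Lemma~\ref{lem:level} to $T_i$, and put $T_{i+1}=\widehat{T_i}$ and $M_{i+1}=\gamma M_i/r$. We choose $r_0\ge\gamma^2$, so that $M_{i+1}\le M_i/\sqrt r$. The process therefore stops at a level
\[
L=\Oo(\log N/\log r)=\Oo(\sqrt{\log N}),
\]
where $T_L$ has fewer than $r$ triangles.

We now define the drawing that the data structure represents. Draw $T_L$ on an $r\times r$ grid with the prescribed outer triangle, using a fixed deterministic implementation of Schnyder's algorithm~\cite{Sch90}. Every triangle has area at least $1/2$ and sides shorter than $2r$, so its width is at least $1/(2r)$. Scale by $200r\lambda^L$ to obtain a $100\lambda^L$-drawing. Then lift it $L$ times. By Lemma~\ref{lem:lift}, this gives a $100\lambda^i$-drawing of $T_i$ for every $i$. All vertices stay inside the outer triangle, so all coordinates are at most
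\[
200r^2\lambda^L=r^{\Oo(L+1)}=N^{\Oo(1)} .
\]
None of these coordinates is stored.

\begin{theorem}\label{thm:tri}
Let $T$ be a triangulation that never has more than $N$ triangles. A drawing of $T$ on an $N^{\Oo(1)}\times N^{\Oo(1)}$ grid can be maintained deterministically, so that initialization and updates of total size $U$ take $(N+U)\,2^{\Oo(\sqrt{\log N})}$ time. The position of a vertex, and a triangle containing a given point, can be found in $2^{\Oo(\sqrt{\log N})}$ worst-case time.
\end{theorem}
\begin{proof}
Let $U_i$ be the total size of the updates of $T_i$. By Lemma~\ref{lem:level}, $U_{i+1}\le\gamma(U_i+N)$, and so $U_i\le(2\gamma)^i(U+N)$. The total time is $(N+U)\,2^{\Oo(L)}r^{\Oo(1)}$, as claimed.

Let $\draw(i,\tau)$ return the positions of the vertices of a triangle $\tau$ in the drawing of $T_i$. For $i=L$, it runs Schnyder's algorithm. For $i<L$, it finds the region of $\tau$, calls $\draw(i+1,\cdot)$ on the $\Oo(1)$ triangles named in Lemma~\ref{lem:lift}(a), and lifts. The recursion has depth $L$ and constant branching, so it takes $2^{\Oo(L)}r^{\Oo(1)}$ time. To find the position of a vertex, call $\draw(0,\tau)$ for a triangle $\tau$ that contains it.

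To locate a point, first locate it in $T_L$ by brute force. If it lies in the unbounded face, report the outer triangle. Otherwise, suppose we have a triangle of $T_{i+1}$ that contains it, and let $R$ be the region of $T_i$ to which that triangle belongs. Draw the $\Oo(r)$ triangles of $T_i$ in the regions within distance $2D$ of $R$. By Lemma~\ref{lem:lift}(b), one of them contains the point. Repeat until $i=0$.
\end{proof}

\section{From triangulations to planar graphs}\label{sec:graphs}

It remains to maintain a triangulation that contains the dynamic graph $G$ as a subgraph. We use the following result of Holm and Rotenberg~\cite[Theorem~2]{HR20}, which builds on~\cite{HR17}.

A planar embedding of a fully dynamic planar graph can be maintained deterministically in $\Oo(\log^3n)$ amortized time per deletion or attempted insertion, where an insertion that would violate planarity is rejected. The neighbours of an edge in the cyclic orders at its ends can be found in $\Oo(\log^2 n)$ time. The algorithm modifies the embedding only by explicit edge insertions, edge deletions and \emph{flips}. A flip cuts out a subgraph at one or two vertices, through at most four corners, possibly mirrors it, and reattaches it. We call these three modifications \emph{elementary}. Their amortized number is at most the running time.

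\subsection{Making the graph connected}

Obtain $G^+$ from $G$ by adding a vertex $h$, one \emph{link} from $h$ to each component of $G$, and three pendant edges at $h$ and at every vertex of $G$. Then $G^+$ is connected and has no vertex of degree two. All added edges are bridges. So $G^+$ is planar exactly when $G$ is, and in any drawing the faces of $G^+$ correspond one-to-one to those of $G$.

We run the algorithm of~\cite{HR20} on $G^+$. Before inserting an edge between two components of $G$, we delete the link of one of them. After a deletion that splits a component, we add a link to the part that lacks one. Components and their links are tracked with the polylogarithmic connectivity structure of Holm, de Lichtenberg and Thorup~\cite{HLT01}, in whose spanning forest we mark the ends of the links.

\subsection{Triangulating the faces}

A \emph{corner} is a vertex together with an unordered pair of edges that are consecutive around it; a leaf has a single corner. Each edge has two \emph{sides}. We name a side by its edge and the two corners between which a face boundary traverses it. Since no vertex has degree two, distinct corners and sides have distinct names.

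These names do not change when a subgraph is mirrored. An elementary modification therefore changes corners and sides only at the $\Oo(1)$ edges next to the places where it cuts or attaches. We find the changes by $\Oo(1)$ queries to the embedding.

The boundary of each face is a cycle of length at least four in which corners and sides alternate. We call it the \emph{ring} of the face. An elementary modification cuts and rejoins the rings at $\Oo(1)$ places.

For each ring, omit one of its edges, and store the remaining path in a balanced binary tree whose leaves are the edges of the path. Each node stores the two ends of its subpath, and a lazy reversal bit. The two children of an internal node have three ends between them, and these form \emph{the triangle of the node}. The triangles of all internal nodes triangulate the polygon bounded by the ring. Splitting or concatenating trees changes $\Oo(\log n)$ of these triangles, and reversing a tree changes none.

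Let $T$ have as vertices the vertices, corners and sides of $G^+$. Its triangles are:
\begin{itemize}[noitemsep]
\item $\{u,v,s\}$ for each side $s$ of each edge $uv$;
\item $\{v,c,s\}$ for each corner $c$ at a vertex $v$ and each of the two sides $s$ next to $c$;
\item the triangles of all internal tree nodes.
\end{itemize}
Any triangle may serve as the outer one, and we choose another when it is removed.

\begin{lemma}\label{lem:aux}
$T$ is a triangulation with $\Oo(n)$ triangles that contains $G$ as a subgraph. Each update of $G$ causes an update of $T$ of polylogarithmic amortized size, which is found in polylogarithmic amortized time.
\end{lemma}
\begin{proof}
As $G^+$ is connected, each of its faces is a disc. The first two kinds of triangles fill the strip between the boundary of the face and its ring, and the third kind fills the ring. The graph is simple, because the rings are disjoint cycles of new vertices, a side is joined once to each end of its edge, and a corner is joined once to its vertex.

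Each elementary modification changes $\Oo(\log n)$ triangles. In the middle of an update, $G^+$ may be disconnected, but its rings are still defined. We collect the net change over the whole update of $G$ and pass it on as a single update of $T$.
\end{proof}

The construction does not depend on who chooses the flips. In particular, it also applies to a connected graph whose embedding is controlled by the user through the insertions, deletions and flips of~\cite{HR17}. The drawing then realizes the user's embedding up to reflection.

Putting the pieces together gives our main result.

\begin{theorem}\label{thm:main}
There is a deterministic data structure that maintains a crossing-free straight-line drawing of an $n$-vertex planar graph on an $n^{\Oo(1)}\times n^{\Oo(1)}$ integer grid, under edge deletions and edge insertions. An insertion is rejected if and only if it would make the graph non-planar.
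\begin{enumerate}
\item Initialization with the empty graph, followed by any $m$ updates, takes $(n+m)\,2^{\Oo(\sqrt{\log n})}$ time in total.
\item The queries $\position(v)$ and $\locate(p)$ take $2^{\Oo(\sqrt{\log n})}$ worst-case time and do not change the drawing.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:tri} to the triangulation of Lemma~\ref{lem:aux}, with $N=\Oo(n)$, and restrict its drawing to $G$. This gives the bounds for updates and for $\position$.

For $\locate(p)$, find a triangle that contains $p$, and draw it. If $p$ lies on a vertex or edge of this triangle that belongs to $G$, report that vertex or edge. Otherwise, the triangle has a corner or a side among its vertices, and $p$ lies in the face of $G$ that corresponds to the ring through it. Report the root of that ring's tree as the name of the face.
\end{proof}

\end{document}
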